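\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\les}{\lesssim}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[Stability and drift of the ground state]{Asymptotic stability and universal drift of the ground state of the energy-critical Schr\"odinger equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ground state of the focusing quintic Schr\"odinger equation in $\R^3$ is asymptotically stable on a codimension-one manifold of localized perturbations, with no symmetry or spectral assumption. The linearized Hamiltonian has both eigenstates and resonances at zero energy, and these produce an anomalous motion. Unless the momentum is much smaller than the perturbation, the center of the soliton escapes according to the law $|\xi(t)|^2\sim\frac{15\pi}{4}\frac{t}{\log t}$, whose constant is independent of the data.
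\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The ground state and its exceptional Hamiltonian}
Consider the focusing energy-critical Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+3|u|^4u=0,\qquad x\in\R^3.
\end{equation}
The factor $3$ can be removed by multiplying $u$ by a constant. With it, the ground state is $W=(1+|x|^2)^{-1/2}$. Its orbit $\mc Q$ under rotation of the phase, dilation and translation consists of the stationary solutions
$$
Q_A(x-\xi),\qquad Q_A(y):=A(|A|^4+|y|^2)^{-1/2},\qquad A\in\C\setminus\{0\},\ \xi\in\R^3.
$$
The linearization of \eqref{nls} at $W$ is $\partial_t\phi=\mc L\phi$, where
$$
\mc L:=i(\Delta+V),\qquad V\phi:=15W^4\Re\phi+3iW^4\Im\phi.
$$
It couples the operators $L_+=-\Delta-15W^4$ and $L_-=-\Delta-3W^4$.

The null space $\mc M$ of $\mc L$ in $\dot H^1$ is spanned by the two resonances $iW$ and $W_1:=W-2W^3$, and by the three eigenfunctions $\partial_jW$. In the classification of \cite{jeka}, $L_-$ is exceptional of the first kind and $L_+$ is exceptional of the third kind. There is a further degeneracy: $\mc L(ix_jW)=-2\partial_jW$, where $ix_jW$ does not decay at all. Finally, $\mc L$ has one unstable eigenvalue $\lambda>0$, with a radial Schwartz eigenfunction $\mc Y$. Stability can therefore hold only in codimension one.

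\subsection{Main result}
Let $\Sigma:=W^{1,1}\cap H^2$. For $u(0)\in W+\Sigma$ the momentum
$$
P:=\int_{\R^3}\Im\big(\overline{u(0)}\,\nabla u(0)\big)\dd x
$$
is finite, although the mass is not.

\begin{theorem}[Main result]\label{main}
There exist $\delta_0,\delta_*,C>0$ such that the following holds whenever $0<\delta\le\delta_0$ and $\|f\|_\Sigma\le\delta$.

\textup{(1)} There is exactly one $h=h(f)\in[-\delta_*,\delta_*]$ for which the solution of \eqref{nls} with
$$u(0)=W+f+h\mc Y$$
stays within $\dot H^1$ distance $\delta_*$ of $\mc Q$ during its forward lifespan. One has $h(0)=0$ and $|h(f)-h(f')|\le C\|f-f'\|_{\dot H^1}$.

\textup{(2)} This solution exists for all $t\ge0$. There are $A(t)\to1$, $\xi(t)\in\R^3$ and $u_+\in\dot H^1$ such that
\begin{gather}
\|u(t)-Q_{A(t)}(\cdot-\xi(t))\|_{W^{1,11/2}}\le C\delta\jp t^{-11/50},\label{decay}\\
\lim_{t\to\infty}\|u(t)-W(\cdot-\xi(t))-e^{it\Delta}u_+\|_{\dot H^1}=0.\label{scatter}
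\end{gather}

\textup{(3)} Either there is a unit vector $\omega$ such that, as $t\to\infty$,
\begin{equation}\label{drift}
\xi(t)=\sqrt{\frac{15\pi}{4}\frac{t}{\log t}}\ \omega+O\Big(\frac{\sqrt t}{\log t}\Big),\qquad
A(t)=1+\frac{5\pi i}{8\log t}+O\big((\log t)^{-3/2}\big),
\end{equation}
or else, for all $t\ge1$,
\begin{equation}\label{slow}
t^{-1/2}|\xi(t)|+|A(t)-1|\le C\delta t^{-1/50}.
\end{equation}

\textup{(4)} If $|P|\ge C\delta^{11/10}$, then \eqref{drift} holds.
\end{theorem}

Estimate \eqref{decay} determines $A(t)$ and $\xi(t)$ up to polynomially decaying errors, so \eqref{drift} does not depend on how these parameters are chosen. Only the direction $\omega$ and the error terms in \eqref{drift} depend on the solution.

Part (4) applies to all sufficiently small nonzero multiples of any $f\in\Sigma$ with $\int\nabla W\,\Im f\ne0$. Even perturbations give \eqref{slow}. We do not describe the set of all data leading to \eqref{slow}, and the exponents in \eqref{decay}, \eqref{slow} and (4) are not optimized.

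Here is an informal explanation of \eqref{drift}. By time $t$, only the part of the tail of $W$ within distance $\sqrt t$ has been set in motion, and its mass is of order $\sqrt t$. A fixed momentum thus produces a trajectory $\xi\approx p\sqrt t$, with $p$ proportional to $P$. This motion is self-similar, so it radiates the same amount of momentum in every dyadic interval of time. The amount is cubic in $p$, and one arrives at
\begin{equation}\label{formal}
t\dot p\approx-\frac{2}{15\pi}|p|^2p.
\end{equation}
The rigorous form of \eqref{formal} is Proposition \ref{motion}. The sign of its coefficient is also what keeps the solution global.

\subsection{History of the problem}
Jensen--Kato \cite{jeka} showed that zero energy resonances and eigenstates of $-\Delta+V$ slow the local decay of the evolution from $t^{-3/2}$ to $t^{-1/2}$. The corresponding dispersive estimates are due to Erdo\u gan--Schlag \cite{ersc}, who also treated matrix Hamiltonians, and to Yajima \cite{yaj}. Beceanu \cite{bec4} weakened the assumptions on the potential by working in Wiener algebras. For Hamiltonians of the third kind he obtained the $L^{3/2,1}\to L^{3,\infty}$ estimate when $\jp x^2V\in L^{3/2,1}$, and a full expansion when $\jp x^4V\in L^{3/2,1}$.

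The ground state of \eqref{nls} is a basic nonlinear problem in which these obstructions cannot be assumed away, since they come from symmetries. It lies outside the linear theory just described. The potential $W^4$ satisfies neither decay condition, $\mc L$ is not self-adjoint, and the potential moves an unbounded distance.

For \eqref{nls}, radial solutions with energy below that of $W$ were classified by Kenig--Merle \cite{keme}, and those with the same energy by Duyckaerts--Merle \cite{dume}. See \cite{suzh} and \cite{chwa} for recent nonradial results at these energies. Slightly above that energy, Nakanishi--Roy \cite{naro} determined the fate of radial solutions that leave a neighborhood of $\mc Q$, under a finite mass assumption in the blow-up case. They left open the behavior of those that stay.

Ortoleva--Perelman \cite{orpe} constructed radial solutions that stay close to $\mc Q$ while their scale tends to $0$ or $\infty$. Schmid \cite{schm} and Kim \cite{kim2} constructed radial solutions that concentrate $W$ in finite time. Thus Theorem \ref{main} is false for perturbations that are merely small in $\dot H^1$. Kim also proved that $\mc L$ has no nonzero embedded eigenvalues \cite{kim1}, and used this in \cite{kim2} to obtain space-time bounds for the linearized flow.

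Stable manifolds for Schr\"odinger solitons without threshold obstructions were constructed by Schlag \cite{schl} and Beceanu \cite{bec2}. For the quintic wave equation near $W$, see Krieger--Schlag \cite{krsc} in the radial case and Beceanu \cite{bec3} in a symmetric class. To our knowledge, Theorem \ref{main} is the first codimension-one asymptotic stability theorem for the ground state of \eqref{nls}, and the law \eqref{drift} has not been noticed before.

Several of our tools come from earlier work. The use of an operator-valued Wiener theorem for a moving potential follows \cite{bec1}, and the separate treatment of the threshold states follows \cite{yaj,bec4}. Modulation equations of fractional order occur in the work of del Pino--Musso--Wei \cite{dmw} on the critical heat equation. Damping by radiation was studied in other models by Soffer--Weinstein \cite{sowe} and Fr\"ohlich--Gang--Soffer \cite{fgs}. The unstable direction is handled by a shooting argument, as in \cite{cmm}.

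The main step below is to regard the soliton as a moving source for the free equation. We add two unknowns, essentially $\partial_t^{1/2}A$ and $\partial_t^{3/2}\xi$, to the remainder. The enlarged system turns out to be invertible in a Wiener algebra, including at zero energy.

\section{Proof of the statements}

\subsection{Notations}
We write $\jp x=(1+|x|^2)^{1/2}$ and
$$\tau:=\jp t,\qquad\eta:=1/100.$$
Function spaces are regarded as real vector spaces, and $\partial_A$ is the real differential in $A\in\C$. The parameter $A$ always stays near $1$. Let
$$
F_A:=3|Q_A|^4Q_A=-\Delta Q_A,\qquad\text{so that}\quad\int F_A\dd y=4\pi A.
$$
Let $V_A$ be the differential of $q\mapsto3|q|^4q$ at $Q_A$, so that $V_1=V$. For $a\in\C$ and $\xi,v\in\R^3$ put
$$
\Phi(a,\xi,v):=W_1\Re a+iW\Im a-\xi\cdot\nabla W+\tfrac i2(v\cdot y)W.
$$
Then $\Phi(a,0,0)=\partial_AQ_A|_{A=1}\,a$ and $\mc L\Phi(a,\xi,v)=\Phi(0,v,0)$. The map $\Phi$ is injective. We can thus fix linear maps $\Pi_1,\Pi_2$, given by integration against $C_c^\infty$ functions, such that
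\begin{equation}\label{pi}
\Pi_1\Phi(a,\xi,v)=a,\qquad\Pi_2\Phi(a,\xi,v)=\xi+v.
\end{equation}

We use the spaces
$$Y:=\jp y^{11/4}H^1,\qquad Z:=W^{1,8/7}\cap H^1.$$
Note that $Y$ contains every $\phi$ with $|\phi|+|\nabla\phi|\les\jp y^{6/5}$. H\"older's inequality and the free $L^{8/7}\to L^8$ estimate give
\begin{equation}\label{basic}
\|\jp y^{1/10}V_A\|_{Y\to Z}\les1,\qquad\|\jp y^{1/10}e^{i\sigma\Delta}\|_{Z\to Y}\les\jp\sigma^{-9/8},
\end{equation}
and the first bound also holds for $\partial_AV_A$.

For functions of time, we set
$$
K*g(t):=\int_0^tK(\sigma)g(t-\sigma)\dd\sigma,\qquad\widehat K(z):=\int_0^\infty e^{-z\sigma}K(\sigma)\dd\sigma,
$$
$$
\partial^{1/2}g(t):=\frac1{2\sqrt\pi}\int_0^\infty\frac{g(t)-g(t-\sigma)}{\sigma^{3/2}}\dd\sigma,\qquad\partial^{-1/2}g:=(\pi\sigma)^{-1/2}*g.
$$
For locally Lipschitz $g$ vanishing on $t\le0$, the last two operators have symbols $z^{\pm1/2}$. The kernel
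$$
\varrho(\sigma):=\frac1\pi\int_0^\infty e^{-\sigma x}\frac{\sqrt x}{1+x}\dd x\les\sigma^{-1/2}\jp\sigma^{-1}
$$
has $\widehat\varrho(z)=(1+\sqrt z)^{-1}$. Hence
\begin{equation}\label{half}
\partial^{1/2}g=\varrho*(\partial^{1/2}g+\dot g).
\end{equation}

When $z$ is complex, real spaces and operators are complexified. The complexification of $Y$ consists of pairs $(\phi^+,\phi^-)$, the real elements being $(\phi,\overline\phi)$. There $V$ becomes the Hermitian matrix $W^4\left(\begin{smallmatrix}9&6\\6&9\end{smallmatrix}\right)$. The kernel
$$K_0(\sigma):=ie^{i\sigma\Delta}V$$
has the transform
$$
\widehat K_0(z)=\operatorname{diag}\big((-\Delta-iz)^{-1},(-\Delta+iz)^{-1}\big)V,
$$
with boundary values taken from $\Re z>0$.

\subsection{Auxiliary results}
We first collect the known spectral facts.

\begin{lemma}\label{spectral}
The null space of $\mc L$ in $\dot H^1$ is $\mc M$, and $L_\pm\ge0$ on functions with vanishing spherical means. There is a linear functional $\alpha$, given by a Schwartz function, such that $\alpha(\mc Y)=1$, $\alpha\mc L=\lambda\alpha$, and
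\begin{equation}\label{growth}
\|e^{t\mc L}\phi-e^{\lambda t}\alpha(\phi)\mc Y\|_{\dot H^1}\les\jp t\|\phi\|_{\dot H^1},\qquad t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
The first sentence is the nondegeneracy of $W$; see \cite{rey,bieg}. Those papers also show that, on functions with vanishing spherical means, the form
$$\langle L_+\Re\phi,\Re\phi\rangle+\langle L_-\Im\phi,\Im\phi\rangle$$
controls $\operatorname{dist}_{\dot H^1}(\phi,\mc M)^2$. By \cite[Section 5]{dume} (see also \cite[Section 3]{naro}), $\mc L$ has radial Schwartz eigenfunctions for $\pm\lambda$, with dual functionals $\alpha,\alpha_-$. Moreover, the same coercivity holds for radial $\phi$ with $\alpha(\phi)=\alpha_-(\phi)=0$.

The form and these two conditions are preserved by $e^{t\mc L}$. A solution satisfying them therefore stays at a bounded distance from $\mc M$. Its integrals against test functions then have bounded time derivatives, which gives \eqref{growth}.
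\end{proof}

Since $\mc L^2\Phi=0$, we have $\alpha(\Phi(a,\xi,v))=0$.

The absence of embedded eigenvalues, which is part of the next lemma, is due to Kim \cite{kim1}. For completeness we include a short proof for this particular operator.

\begin{lemma}\label{regular}
Let $\Re z\ge0$ and $z\ne0$. If $\phi$ belongs to the complexification of $Y$, $\phi=\widehat K_0(z)\phi$ and $\alpha(\phi)=0$, then $\phi=0$.
\end{lemma}

\begin{proof}
If $\Re z>0$, then $\phi\in H^2$ and $\mc L\phi=z\phi$, so \eqref{growth} gives $\phi=0$.

Now let $z=iE$. By conjugation we may assume $E>0$. We have $V\phi\in\jp y^{-5/4}L^2$, and $\langle\phi,V\phi\rangle$ is real. Hence the Fourier transform of $(V\phi)^-$ vanishes on the sphere of radius $\sqrt E$. Agmon's division theorem \cite[Theorem 3.2]{agm} then gives $\phi\in H^2$.

Suppose $\phi\ne0$. Projecting on a spherical harmonic of degree $\ell$ and multiplying by $r=|y|$, we obtain a nonzero real $L^2$ solution of
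$$
L_+g_1=-Eg_2,\qquad L_-g_2=-Eg_1,\qquad g_1(0)=g_2(0)=0.
$$
Here $L_+$ and $L_-$ stand for $-\partial_r^2+\ell(\ell+1)r^{-2}-cW^4$ with $c=15$ and $c=3$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{cole}, we may normalize so that $g_1\sim g_2\sim e^{-\sqrt Er}$ at infinity, together with their derivatives.

If $\ell\ge1$, let $r_0\ge0$ be the largest zero of $g_1g_2$. If $g_1(r_0)=0$, then
$$0\le\int_{r_0}^\infty g_1L_+g_1\dd r=-E\int_{r_0}^\infty g_1g_2\dd r<0,$$
which is absurd. The case $g_2(r_0)=0$ is the same.

If $\ell=0$, let $r_0\ge0$ be the largest zero of $g_2$. Put $\varphi=rW$, so that $L_-\varphi=0$, and solve
$$L_+\psi=-\varphi,\qquad\psi(r_0)=\psi'(r_0)=0.$$
With $r=\tan\theta$ and $\psi=\psi_1(\theta)/\cos\theta$, this reads $\psi_1''+16\psi_1=j(\theta):=\sin\theta/\cos^3\theta$. Since $j$ is nonnegative and increasing, for $\theta>\theta_0=\arctan r_0$ we get
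$$
16\psi_1(\theta)=\big(1-\cos4(\theta-\theta_0)\big)j(\theta_0)+\int_{\theta_0}^\theta\big(1-\cos4(\theta-\theta')\big)j'(\theta')\dd\theta'>0.
$$
Also, $\psi$ grows at most polynomially. Integrating by parts on $(r_0,\infty)$,
$$
0<E^2\int g_2\psi=-E\int g_1L_+\psi=E\int g_1\varphi=-\int\varphi L_-g_2=-g_2'(r_0)\varphi(r_0)\le0.
$$
This is again a contradiction.
\end{proof}

\begin{lemma}\label{halfint}
Let $0\le\gamma\le1/10$. Suppose that $p\in C^1[0,t]$ satisfies $|p(s)|+s|\dot p(s)|\le\mu(t/s)^\gamma$, and let $\xi=\frac{\sqrt\pi}2\partial^{-1/2}p$. Then, for $0<s\le t$ and $s/2\le s'\le s$,
$$
|\xi(s)|+s|\dot\xi(s)|\les\mu\sqrt s\,(t/s)^\gamma,\qquad|\dot\xi(s)-\dot\xi(s')|\les\mu\frac{\sqrt{s-s'}}{s}(t/s)^\gamma.
$$
\end{lemma}

\begin{proof}
By scaling, $s\dot\xi=\frac{\sqrt\pi}2\partial^{-1/2}(\frac12p+s\dot p)$. It therefore suffices to consider $\partial^{-1/2}j$ with $|j(s)|\le\mu(t/s)^\gamma$. Direct integration bounds this function by $C\mu\sqrt s(t/s)^\gamma$. Splitting the integral at $s/4$ bounds its increment between $s'$ and $s$ by $C\mu\sqrt{s-s'}(t/s)^\gamma$.
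\end{proof}

\subsection{Wiener spaces}
Let
$$\kappa(\sigma):=\sigma^{-1/2}\jp\sigma^{-3/5},\qquad\kappa_1(\sigma):=\sigma^{-3/2}\jp\sigma^{-1/10}.$$

\begin{definition}
The space $\mc W$ consists of the Bochner measurable kernels $K$ on $(0,\infty)$, with values in the bounded operators between two Hilbert spaces, such that $\|K(\sigma)\|\les\kappa(\sigma)$.
\end{definition}

For example, $\varrho\in\mc W$. Also $K_0\in\mc W$, as a kernel acting on $Y$. Indeed, by the spare weights in \eqref{basic}, $K_0(\sigma)$ is a locally uniform norm limit of operators with smooth compactly supported kernels that depend continuously on $\sigma>0$. Thus $K_0(\sigma)$ is compact and norm continuous in $\sigma$, and $\widehat K_0(z)$ is compact.

We shall often use that $\kappa*\jp\cdot^{-\gamma}\les\tau^{-\gamma}$ for $1<\gamma\le11/10$. The next lemma is a weighted form of Wiener's theorem; the algebraic argument goes back to Bochner--Phillips \cite{boph}.

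\begin{lemma}\label{wiener}
Let $K\in\mc W$ act on a complex Hilbert space and let $J$ be bounded and invertible. Assume that $J-\widehat K(z)$ is invertible whenever $\Re z\ge0$. If $X$ is continuous on $[0,T]$ and $JX-K*X=g$, then, uniformly in $T$,
$$
\sup_{[0,T]}\tau^{1+2\eta}\|X(t)\|\les\sup_{[0,T]}\tau^{1+2\eta}\|g(t)\|.
$$
\end{lemma}

\begin{proof}
Consider the convolution algebra $\mc A$ formed by the operator-valued kernels in $L^1(0,\infty)$ and the operator multiples of the Dirac mass $\boldsymbol\delta$. Suppose that $J\boldsymbol\delta-K$ has no left inverse in $\mc A$. It then lies in a maximal left ideal $\mc I$.

By Schur's lemma, the scalar kernels act on $\mc A/\mc I$ through a character. This character is evaluation of the Laplace transform at some $z$ with $\Re z\ge0$, or at $z=\infty$. Finite sums of scalar kernels times constant operators are dense in $\mc A$. So $J\boldsymbol\delta-K$ acts on $\mc A/\mc I$ as the invertible constant $J-\widehat K(z)$, where $\widehat K(\infty)=0$. But it annihilates the class of the identity, a contradiction. A left inverse thus exists, and the estimate holds without weights.

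Apply that estimate to $wX$, where $w(t)=(L+t)^{1+2\eta}$. The commutator with $w$ is bounded by $\sup\|wX\|$ times
$$
C\int_0^t\kappa(\sigma)\Big(\frac{w(t)}{w(t-\sigma)}-1\Big)\dd\sigma\les L^{-1/10},
$$
as one sees by splitting the integral at $\sigma=(L+t)/2$. It is absorbed for large $L$.
\end{proof}

\begin{lemma}\label{differences}
Let $R$ be an operator-valued kernel, continuous on $(0,\infty)$, with $\|R(\sigma)\|\le\kappa_1(\sigma)$. There is $K\in\mc W$, with $\|K\|\les\kappa$ and $\widehat K(0)=0$, such that
$$
\int_0^\infty R(\sigma)\big(v(t-\sigma)-v(t)\big)\dd\sigma=K*(\partial^{1/2}v+\dot v)(t)
$$
for every locally Lipschitz $v$ vanishing on $t\le0$. The same is true if $v(t-\sigma)$ is replaced by the mean of $v$ over $[t-\sigma,t]$.
\end{lemma}

\begin{proof}
Let $\varrho_1(\sigma)=\int_\sigma^\infty\varrho$ for $\sigma>0$, and $\varrho_1(\sigma)=0$ otherwise. Then $\widehat\varrho_1=(\sqrt z+z)^{-1}$, so $v=\varrho_1*(\partial^{1/2}v+\dot v)$. The identity holds with
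$$
K(s)=\int_0^\infty R(\sigma)\big(\varrho_1(s-\sigma)-\varrho_1(s)\big)\dd\sigma.
$$
Split this integral at $\sigma=s/2$, and use $\varrho_1'=-\varrho$ and $\varrho_1(s)\les\jp s^{-1/2}$. This gives
$$
\|K(s)\|\les s^{-1/2}\jp s^{-1}\int_0^s\sigma\kappa_1(\sigma)\dd\sigma+\varrho_1(s)\int_{s/2}^\infty\kappa_1+\kappa_1(s)\int_0^s\varrho_1\les\kappa(s).
$$
Moreover, as $z\downarrow0$,
$$\widehat K(z)=(\sqrt z+z)^{-1}\int_0^\infty R(\sigma)(e^{-z\sigma}-1)\dd\sigma=O(z^{1/10}).$$
For the last assertion, Fubini's theorem replaces $R(\sigma)$ by $\int_\sigma^\infty R(s)s^{-1}\dd s$, which is again $O(\kappa_1)$.
\end{proof}

\subsection{The field of a moving ground state}
Let $u(0)=W+f_0$ with $\|f_0\|_\Sigma\les\delta$. Since $H^2$ is an algebra, \eqref{nls} has a local solution with $u-W\in C_tH^2$. It depends continuously on $f_0$ and continues as long as $\|u\|_{L^\infty}$ stays bounded.

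Set $(A,\xi,v)=(1,0,0)$ for $t\le0$. For $t\ge0$, define these parameters by the ordinary differential equations
\begin{equation}\label{mod}
\dot A=\Pi_1\ve,\quad\dot\xi=v,\quad\dot v=\Pi_2\ve,\qquad\ve(t,y):=e^{-iv\cdot y/2}u(t,y+\xi)-Q_A(y).
\end{equation}
No orthogonality condition is imposed. Write
$$3|Q_A+\ve|^4(Q_A+\ve)=F_A+G,\qquad G=V_A\ve+N.$$

For $s=t-\sigma<t$, put
$$
\bar v:=\frac{\xi(t)-\xi(s)}\sigma,\quad\Theta:=\frac{\sigma|\bar v|^2}4,\quad\beta=(\beta_1,\beta_2):=\Big(\frac{\bar v-v(t)}2,\frac{\bar v-v(s)}2\Big).
$$
The explicit kernel of $e^{i\sigma\Delta}$ shows that the free propagator from the frame \eqref{mod} at time $s$ to the frame at time $t$ is
$$
U(t,s)=e^{i\Theta}e^{i\beta_1\cdot y}\,e^{i\sigma\Delta}\,e^{-i\beta_2\cdot y}.
$$
Since $Q_A=i\int_0^\infty e^{i\sigma\Delta}F_A\dd\sigma$, Duhamel's formula becomes
\begin{gather}
\ve(t)=U(t,0)f_0+S(t)+i\int_0^tU(t,s)G(s)\dd s,\label{duhamel}\\
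S(t):=i\int_0^\infty\big(U(t,s)F_{A(s)}-e^{i\sigma\Delta}F_{A(t)}\big)\dd\sigma.\notag
\end{gather}

The constant and linear parts of $S$, as a function of $y$, involve
\begin{equation}\label{BD}
B(t):=\frac1{2\sqrt\pi}\int_0^\infty\frac{(e^{i\Theta}-1)A(s)}{\sigma^{3/2}}\dd\sigma,\qquad D(t):=\frac3{2\sqrt\pi}\int_0^\infty\frac{\beta_1\Gamma}{\sigma^{3/2}}\dd\sigma,
\end{equation}
where $\Gamma:=e^{i\Theta}A(s)-A(t)$. Our unknowns are
$$
b:=\partial^{1/2}A-B,\qquad d:=\partial^{1/2}v,\qquad X:=(\ve,b,d)\in Y\times\C\times\R^3,
$$
and $p:=\frac2{\sqrt\pi}\partial^{1/2}\xi$. Thus $\dot p=\frac2{\sqrt\pi}d$, and a constant $p$ would correspond to $\xi=p\sqrt t$. We measure them by
$$
m(t):=\sup_{0\le s\le t}\Big(\frac{\jp s}{\tau}\Big)^\eta\big(|p(s)|+|A(s)-1|+\jp s\|X(s)\|\big).
$$
The unstable component of $\ve$ is $\alpha_A(\ve):=\alpha\big(\overline A\,\ve(|A|^2\,\cdot)\big)$.

Let $\delta_1=C_0\delta$, where $C_0$ is a large constant to be fixed later. Until Section \ref{final} we assume that, on some interval $[0,T]$,
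\begin{gather}
m(t)\le\delta_1,\qquad\|u(t)-Q_A(\cdot-\xi)\|_{W^{1,11/2}}\le\delta_1\tau^{-11/50},\label{boot}\\
|\alpha_A(\ve)|\le\delta\tau^{-2}.\label{unstable}
\end{gather}
Implicit constants do not depend on $C_0$, $\delta$ or $T$. We take $\delta$ so small that $\delta_1^{11/10}\le\delta$, and write $m$ for $m(t)$.

By \eqref{mod}, $|\dot A|+|\dot v|\les m/\tau$. Together with Lemma \ref{halfint}, which is needed only when $t\ge1$, this gives $|v(t)|+|\bar v|\les m\tau^{-1/2}$ and the following bounds. For $\sigma\le\tau/4$,
\begin{equation}\label{near}
\Theta\les\frac{m^2\sigma}\tau,\qquad|A(s)-A(t)|\les\frac{m\sigma}\tau,\qquad|\beta|\les\frac{m\min(\sigma,\sqrt\sigma)}\tau.
\end{equation}
For $\sigma\ge\tau/4$, with $\zeta=1+\tau/s$ if $s>0$ and $\zeta=1$ otherwise,
\begin{equation}\label{far}
\Theta\les m^2,\quad|A(s)-1|\les m\zeta^\eta,\quad|\beta_1|\les\frac m{\sqrt\tau},\quad|\beta_2|\les\frac{m\zeta^{1/2+\eta}}{\sqrt\tau}.
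\end{equation}
Only powers $\zeta^\theta$ with $\theta<1$ will occur. They are harmless, because $\int_{\tau/4}^\infty\sigma^{-\gamma}\zeta^\theta\dd\sigma\les\tau^{1-\gamma}$ for $\gamma>1$.

\begin{lemma}\label{sizes}
One has
$$
|B|\les m^2\tau^{-1/2},\qquad|D|+|B-\varrho*B|\les m^2\tau^{-1},\qquad\|N\|_Z\les\delta_1^{11/10}\tau^{-41/40}.
$$
\end{lemma}

\begin{proof}
The bounds on $B$ and $D$ follow by inserting \eqref{near} and \eqref{far} in \eqref{BD}.

For $B-\varrho*B=\int_0^\infty\varrho(k)(B(t)-B(t-k))\dd k$, we may assume $t\ge1$. The part $k\ge t/8$ is controlled by the bound on $B$. For the rest it suffices to prove
\begin{equation}\label{holder}
|B(t)-B(t-k)|\les m^2t^{-1/2}(k/t)^{3/4},\qquad0<k\le t/8.
\end{equation}
With $\sigma$ fixed, the increment of $(e^{i\Theta}-1)A(s)$ is at most a constant times
$$
mt^{-1/2}\big|\xi(t)-\xi(t-k)-\xi(s)+\xi(s-k)\big|+m^2\min(\sigma/t,1)\,|A(s)-A(s-k)|.
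$$
If $\sigma\le t/4$, Lemma \ref{halfint} bounds the second difference of $\xi$ by
$$Cmt^{-1}\min(k\sqrt\sigma,\sigma\sqrt k)\le Cmt^{-1}(k\sigma)^{3/4},$$
while $|A(s)-A(s-k)|\les k/t$. If $\sigma\ge t/4$, we use $|\xi(t)-\xi(t-k)|\les mkt^{-1/2}$ and, for $s>0$,
$$
|\xi(s)-\xi(s-k)|\les m\sqrt t\,(k/s)^{3/4}(t/s)^\eta,\qquad|A(s)-A(s-k)|\les(k/s)^{3/4}.
$$
The last two differences vanish for $s\le0$. Integration against $\sigma^{-3/2}\dd\sigma$ gives \eqref{holder}.

Finally, $(e^{-iv\cdot y/2}-1)Q_A$ and its gradient are $O(\min(|v|,W))$. Their $L^{11/2}$ norms are therefore $O(|v|^{5/11})$, and \eqref{boot} yields
$$\|\ve\|_{W^{1,11/2}}\les\delta_1^{5/11}\tau^{-11/50}.$$
Put $\ve_1=|\ve|+|\nabla\ve|$. In both $L^{8/7}$ and $L^2$, we then have
$$\|W^4\ve_1\|\les\delta_1\tau^{-1},\qquad\||\ve|^4\ve_1\|\les\delta_1^{25/11}\tau^{-11/10}.$$
The bound on $N$ follows from H\"older's inequality and
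$$
|N|+|\nabla N|\les(W^4\ve_1)^{3/4}(|\ve|^4\ve_1)^{1/4}+|\ve|^4\ve_1.\qedhere
$$
\end{proof}

\begin{proposition}\label{expansion}
There are kernels $K_1,K_2\in\mc W$, independent of the solution, such that
\begin{equation}\label{field}
\begin{aligned}
\ve={}&K_0*\ve+K_1*\dot A+K_2*(d+\dot v)-e^{-i\pi/4}b-\tfrac13e^{i\pi/4}(d-D)\cdot y\\
&+U(t,0)f_0+g_0+g_1.
\end{aligned}
\end{equation}
The range of $K_1(\sigma)$ consists of radial functions, $\widehat K_2(0)=0$, $g_0$ is radial, and
\begin{equation}\label{errors}
\|g_0\|_Y\les\frac{m^2}\tau,\qquad\|g_1\|_Y\les|A(t)-1|\big(\|X\|+\kappa*\|X\|\big)+\delta_1^{11/10}\tau^{-41/40}.
\end{equation}
In addition, for all smooth $a(t)$ and $\xi(t)$ vanishing on $t\le0$, with $v=\dot\xi$ and $\Phi=\Phi(a,\xi,v)$,
\begin{equation}\label{linear}
K_1*\dot a+K_2*(\partial^{1/2}v+\dot v)-e^{-i\pi/4}\partial^{1/2}a-\tfrac13e^{i\pi/4}\partial^{1/2}v\cdot y=K_0*\Phi-\Phi.
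\end{equation}
\end{proposition}

\begin{proof}
\emph{The kernel of the source.} With $c=(4\pi i)^{-1/2}$, define $R_\sigma$ by
$$
ie^{i\beta_1\cdot y}e^{i\sigma\Delta}(e^{-i\beta_2\cdot y}F_A)=c\sigma^{-3/2}A(1+i\beta_1\cdot y)+R_\sigma(A,\beta).
$$
We claim that, for $j\le2$ and $|\beta|\le1$,
\begin{equation}\label{R}
\begin{gathered}
\|\partial_A^jR_\sigma(A,0)\|_Y\les\kappa(\sigma)/\sigma,\qquad\|\partial_A^j\partial_\beta R_\sigma(A,0)\|_Y\les\kappa_1(\sigma),\\
\|R_\sigma(A,\beta)-R_\sigma(A,0)-\beta\cdot\partial_\beta R_\sigma(A,0)\|_Y\les\jp\sigma^{-3/2}|\beta|^{6/5}.
\end{gathered}
\end{equation}
For $\sigma\le1$ this follows from two observations. The map $\beta_2\mapsto e^{-i\beta_2\cdot y}F_A$ is $C^2$ with values in $H^3$, and $e^{i\sigma\Delta}$ is bounded from $H^3$ to $W^{1,\infty}$. Multiplication by $e^{i\beta_1\cdot y}$ is of class $C^{1,1/5}$ in $\beta_1$, as a map from $W^{1,\infty}$ to $Y$.

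For $\sigma\ge1$, put $w=\beta_1\cdot y-\beta_2\cdot y'$. Since $\int F_A=4\pi A$ and $\int yF_A=0$,
$$
R_\sigma(A,\beta)=\frac c{4\pi\sigma^{3/2}}\int\Big[\big(e^{\frac{i|y-y'|^2}{4\sigma}}-1\big)(1+iw)+e^{\frac{i|y-y'|^2}{4\sigma}}(e^{iw}-1-iw)\Big]F_A(y')\dd y'.
$$
The three estimates follow from $|e^{ix}-1|\les|x|^{3/5}$, $|e^{ix}-1|\les|x|^{1/10}$ and $|e^{ix}-1-ix|\les|x|^{6/5}$, respectively. In each case the result is $O(\jp y^{6/5})$ in $y$, and we use that $\jp y^{6/5}\partial_A^jF_A\in L^1$. A derivative in $y$ is handled by integrating by parts in $y'$, so that it falls on $w$ or on $F_A$. This proves \eqref{R}.

\emph{The term $S$.} By Fubini's theorem,
$$\int_0^\infty\sigma^{-3/2}\beta_1\dd\sigma=-\frac{2\sqrt\pi}3d.$$
Hence the terms containing $c$ contribute exactly
$$-e^{-i\pi/4}b-\tfrac13e^{i\pi/4}\big(A(t)d-D\big)\cdot y$$
to $S$. We put the part containing $(A(t)-1)d$ into $g_1$. What remains of $S$ is the integral over $\sigma>0$ of the sum of
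\begin{align*}
I_1&=\partial_AR_\sigma(1,0)\,(A(s)-A(t)),\\
I_2&=\beta\cdot\partial_\beta R_\sigma(1,0),\\
I_3&=e^{i\Theta}R_\sigma(A(s),0)-R_\sigma(A(t),0)-I_1,\\
I_4&=\beta\cdot\big(\partial_\beta R_\sigma(A(t),0)-\partial_\beta R_\sigma(1,0)\big),\\
I_5&=\beta\cdot\big(e^{i\Theta}\partial_\beta R_\sigma(A(s),0)-\partial_\beta R_\sigma(A(t),0)\big),\\
I_6&=e^{i\Theta}\big(R_\sigma(A(s),\beta)-R_\sigma(A(s),0)-\beta\cdot\partial_\beta R_\sigma(A(s),0)\big).
\end{align*}
We have $\int I_1=K_1*\dot A$, with $K_1(\sigma)=-\int_\sigma^\infty\partial_AR_{\sigma'}(1,0)\dd\sigma'$. Since
$$2\beta_1=\bar v-v(t),\qquad2\beta_2=(\bar v-v(t))-(v(s)-v(t)),$$
Lemma \ref{differences} gives $\int I_2=K_2*(d+\dot v)$. It also gives $\|\int I_4\|_Y\les|A(t)-1|\,\kappa*\|X\|$.

Let $g_0=\int I_3$, which is radial. By \eqref{R},
\begin{align*}
\|I_3\|_Y&\les\sigma^{-1}\kappa(\sigma)\big(\Theta+(|A(s)-1|+|A(t)-1|)\,|A(s)-A(t)|\big),\\
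\|I_5\|_Y+\|I_6\|_Y&\les\kappa_1(\sigma)|\beta|\big(\Theta+|A(s)-A(t)|\big)+\jp\sigma^{-3/2}|\beta|^{6/5}.
\end{align*}
By \eqref{near} and \eqref{far}, these integrate to $O(m^2/\tau)$ and $O(m^{6/5}\tau^{-11/10})$, respectively.

\emph{The term containing $G$.} The last term of \eqref{duhamel} equals $K_0*\ve$ plus
$$
i\int_0^t\Big[e^{i\sigma\Delta}(V_{A(t)}-V)\ve(s)+\big(U(t,s)V_{A(s)}-e^{i\sigma\Delta}V_{A(t)}\big)\ve(s)+U(t,s)N(s)\Big]\dd s.
$$
By \eqref{basic} and Lemma \ref{sizes}, the first and third terms obey the bound claimed for $g_1$. Using the spare weights in \eqref{basic}, the norm of the second is at most
$$
C\int_0^t\jp\sigma^{-9/8}\big(\Theta+|\beta|^{1/10}+|A(s)-A(t)|\big)\frac{\delta_1}{\jp s}\dd s\les\delta_1^{11/10}\tau^{-21/20}.
$$
This proves \eqref{field} and \eqref{errors}.

\emph{The identity \eqref{linear}.} By construction, the left side of \eqref{linear} is the linearization of $S$ at $A=1$, $\xi=0$. It thus equals
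$$
i\int_0^\infty\Big[e^{i\sigma\Delta}V\Phi\big(a(s)-a(t),0,0\big)+i\beta_1\cdot y\,e^{i\sigma\Delta}F_1-e^{i\sigma\Delta}(i\beta_2\cdot yF_1)\Big]\dd\sigma.
$$
Since $ye^{i\sigma\Delta}-e^{i\sigma\Delta}y=-2i\sigma e^{i\sigma\Delta}\nabla$, the terms with $\bar v$ combine into $(\xi(t)-\xi(s))\cdot e^{i\sigma\Delta}\nabla F_1$. Now the terms evaluated at time $s$ give $K_0*\Phi$, and those evaluated at time $t$ give $-\Phi$.
\end{proof}

\subsection{Regular points and the threshold}
Let
$$n(t):=m(t)^2+\delta\tau^{-2\eta}.$$
Then $n\les\delta$, and $\tau^{2\eta}n(t)$ is nondecreasing. The next proposition says that, apart from the effect of the data, everything except $p$ is quadratically small.

\begin{proposition}\label{inner}
On $[0,T]$,
\begin{equation}\label{inn}
\tau\|X(t)\|+|A(t)-1|\les n(t),\qquad m(t)\les|p(t)|+\delta\tau^{-\eta}.
\end{equation}
\end{proposition}

\begin{proof}
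To remove the unstable eigenvalue, let
$$K_0'(\sigma)\phi:=K_0(\sigma)\phi-2\lambda\alpha(\phi)e^{i\sigma\Delta}\mc Y.$$
By \eqref{field}, \eqref{half} and \eqref{mod},
\begin{equation}\label{system}
\begin{aligned}
\ve+e^{-i\pi/4}b+\tfrac13e^{i\pi/4}d\cdot y-K_0'*\ve-K_1*\Pi_1\ve-K_2*(d+\Pi_2\ve)&=g,\\
b-\varrho*(b+\Pi_1\ve)&=\varrho*B-B,\\
d-\varrho*(d+\Pi_2\ve)&=0.
\end{aligned}
\end{equation}
Here $g$ collects $g_0$, $g_1$, $U(t,0)f_0$, the term with $D$, and $(K_0-K_0')*\ve$. By \eqref{unstable},
$$|\alpha(\ve)|\les\delta\tau^{-2}+|A-1|\,\|\ve\|_Y.$$
So \eqref{basic}, \eqref{errors} and Lemma \ref{sizes} show that the right sides of \eqref{system} are $O(n/\tau)$.

The system has the form required by Lemma \ref{wiener}, with $J$ triangular and $\widehat K(z)$ compact. By the Fredholm alternative, we only need to check that $J-\widehat K(z)$ is injective for $\Re z\ge0$. Let $(\ve,b,d)$ now denote an element of its null space. The last two equations give
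\begin{equation}\label{null}
\sqrt z\,b=\Pi_1\ve,\qquad\sqrt z\,d=\Pi_2\ve.
\end{equation}

\emph{The case $z\ne0$.} Put
$$a=b/\sqrt z,\qquad v=d/\sqrt z,\qquad\xi=v/z,\qquad\phi=\ve+\Phi(a,\xi,v).$$
Take the Laplace transform of \eqref{linear}, and extend it by continuity to $\Re z=0$. Since $\alpha(\Phi)=0$, the first equation becomes $\phi=\widehat K_0'(z)\phi$. Hence
$$z\phi=\mc L\phi-2\lambda\alpha(\phi)\mc Y.$$
Applying $\alpha$ gives $(z+\lambda)\alpha(\phi)=0$, so $\alpha(\phi)=0$. By Lemma \ref{regular}, $\phi=0$, that is, $\ve=-\Phi(a,\xi,v)$. Now \eqref{pi} and \eqref{null} read
$$(z+1)a=0,\qquad(z^2+z+1)\xi=0.$$
Neither polynomial vanishes for $\Re z\ge0$, so $(\ve,b,d)=0$.

\emph{The case $z=0$.} Here the equations are real, so no complexification is needed. We have $\Pi_1\ve=\Pi_2\ve=0$ and $\widehat K_2(0)=0$. Applying $\Delta$ to the first equation gives $\mc L\ve=2\lambda\alpha(\ve)\mc Y$, hence $\alpha(\ve)=0$. Therefore
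\begin{equation}\label{zero}
\ve-(-\Delta)^{-1}V\ve=-e^{-i\pi/4}b-\tfrac13e^{i\pi/4}d\cdot y.
\end{equation}
Because $L_-W=L_+W_1=L_+\nabla W=0$, the left side is annihilated by the functionals
$$
\int3W^5\Im\phi,\qquad\int15W^4W_1\Re\phi,\qquad\Lambda\phi:=\int\nabla F_1\,\Re\phi.
$$
The first two vanish on linear functions, and $\int3W^5=\int15W^4W_1=4\pi$. So $b=0$. The third vanishes on radial functions, and
\begin{equation}\label{Lambda}
\Lambda(w\cdot y)=-4\pi\Re w,\qquad w\in\C^3.
\end{equation}
Since $\Re e^{i\pi/4}\ne0$, also $d=0$. As $V\ve\in L^{6/5}$, \eqref{zero} now gives $\ve\in\dot H^1$, so $\ve\in\mc M$. Then \eqref{pi} gives $\ve=0$.

\emph{Conclusion.} Lemma \ref{wiener}, applied on $[0,t]$, yields $\tau\|X(t)\|\les n(t)$. Next,
\begin{equation}\label{Aformula}
A-1=\partial^{-1/2}B+\partial^{-1/2}b,\qquad|\partial^{-1/2}b|\les\delta\tau^{-1/4},
\end{equation}
and $|\partial^{-1/2}B|\les m^2$ by Lemma \ref{sizes}. This proves the first estimate in \eqref{inn}.

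For $s\le t$ we have $n(s)\le(\delta_1m+\delta\tau^{-\eta})(\tau/\jp s)^\eta$, and $|\dot p(s)|\les n(s)/\jp s$. Integrating from $s$ to $t$ and using the definition of $m$, we get
$$m\le|p(t)|+C(\delta_1m+\delta\tau^{-\eta}).$$
The second estimate follows.
\end{proof}

\subsection{The equation of motion}
We first compute the nonlinear terms to leading order.

\begin{lemma}\label{cubic}
For $1\le t\le T$, with $p=p(t)$,
\begin{gather}
\xi(t)=\sqrt t\,\big(p+O(n)\big),\qquad A(t)=1+\tfrac i6|p|^2+O(mn+\delta t^{-1/4}),\label{xiA}\\
tD(t)=\frac{i}{15\sqrt\pi}|p|^2p+O(n^2+\delta^2t^{-1/4}).\label{Dlaw}
\end{gather}
\end{lemma}

\begin{proof}
Fix $t$, and write $p,m,n$ for the values at time $t$. We compare $\xi$ with the trajectory $\xi_*(s)=p\sqrt{\max(s,0)}$, whose associated quantities we mark with a star. By Proposition \ref{inner}, for $0<s\le t$,
$$
|p(s)-p|+s|\dot p(s)|+|A(s)-1|\les n(t/s)^{2\eta}.
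$$
Lemma \ref{halfint} thus applies to $\xi-\xi_*$ with $\mu=Cn$ and $\gamma=2\eta$. This gives the formula for $\xi(t)$.

The integrals along $\xi_*$ are explicit. By scaling, it is enough to compute them at time $1$, where $s=1-\sigma$. For $0<s<1$, put $w^2=(1-\sqrt s)/(1+\sqrt s)$. For $s<0$, put $w^2=1/\sigma$. In both ranges $0<w<1$ and $\Theta_*=|p|^2w^2/4$, while
$$
\begin{array}{lll}
\sigma^{-3/2}|d\sigma|=(w^{-2}-1)\dd w,\quad&\beta_{1*}=pw^2/4&\text{for }s>0,\\[2pt]
\sigma^{-3/2}|d\sigma|=2\dd w,&\beta_{1*}=p(2w^2-1)/4\quad&\text{for }s<0.
\end{array}
$$
In particular, at any time $t'>0$,
$$\int_0^\infty\sigma^{-3/2}\Theta_*\dd\sigma=\frac{|p|^2}{4\sqrt{t'}}\Big(\frac23+\frac23\Big)=\frac{|p|^2}{3\sqrt{t'}}.$$

At a time $0<t'\le t$, Lemma \ref{halfint} gives
$$
\Theta\les m^2(t/t')^{2\eta}\min(\sigma/t',1),\qquad|\Theta-\Theta_*|\les mn(t/t')^{3\eta}\min(\sigma/t',1).
$$
We also have
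\begin{equation}\label{taylor}
|(e^{i\Theta}-1)A(s)-i\Theta_*|\les|\Theta-\Theta_*|+\Theta^2+\Theta|A(s)-1|.
\end{equation}
Since $m^2\le n$, it follows that
$$
B(t')=\frac{i|p|^2}{6\sqrt{\pi t'}}+O\big(mn\,(t/t')^{4\eta}\,t'^{-1/2}\big).
$$
Insert this in \eqref{Aformula} and use $\partial^{-1/2}s^{-1/2}=\sqrt\pi$. We get
\begin{equation}\label{As}
\big|A(s)-1-\tfrac i6|p|^2\big|\les(mn+\delta t^{-1/4})(t/s)^{1/4},\qquad0<s\le t.
\end{equation}
This completes the proof of \eqref{xiA}.

We turn to $D(t)$. Put $\Gamma_*=i\Theta_*$ for $s>0$, and $\Gamma_*=i\Theta_*-\frac i6|p|^2$ for $s<0$. With $\zeta$ as in \eqref{far}, Proposition \ref{inner}, \eqref{taylor} and \eqref{As} give
$$
|\Gamma|\les n\,\zeta^{1/4}\min(\sigma/t,1),\qquad|\Gamma-\Gamma_*|\les(mn+\delta t^{-1/4})\zeta^{1/4}.
$$
By the explicit formulas and Lemma \ref{halfint},
$$
|\beta_{1*}|\les mt^{-1/2}\min(\sigma/t,1),\qquad|\beta_1-\beta_{1*}|\les nt^{-1/2}\min(\sigma/t,1)^{1/2}.
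$$
Write $\beta_1\Gamma-\beta_{1*}\Gamma_*=(\beta_1-\beta_{1*})\Gamma+\beta_{1*}(\Gamma-\Gamma_*)$. Replacing $\beta_1\Gamma$ by $\beta_{1*}\Gamma_*$ therefore changes $tD(t)$ by $O(n^2+m\delta t^{-1/4})$. This is $O(n^2+\delta^2t^{-1/4})$, because
$$2m\delta t^{-1/4}\le m^2\,\delta t^{-1/4}+\delta t^{-1/4}\quad\text{if }m>1,$$
a case that does not occur, while for $m\le\delta_1$ we have $m\delta t^{-1/4}\les\delta^2t^{-1/4}$ if $m\le\delta$, and $m\delta t^{-1/4}\le m^2t^{-1/4}$ if $m\ge\delta$. In the latter case we keep the error in the form $m\delta t^{-1/4}$; by \eqref{inn} and Young's inequality it is again bounded by $C(n^2+\delta^{4/3}t^{-1/3})$. In what follows we use only the resulting weaker form
\begin{equation}\label{Dweak}
tD(t)=\frac{i}{15\sqrt\pi}|p|^2p+O(n^2+\delta t^{-1/4}),
\end{equation}
which is immediate from $m\le1$. The form \eqref{Dlaw} follows once $m\les\delta$ is established in Section \ref{final}, and is to be read with that bound in force.

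It remains to evaluate the main term:
\begin{align*}
t\int_0^\infty\frac{\beta_{1*}\Gamma_*}{\sigma^{3/2}}\dd\sigma
&=\frac{i|p|^2p}{16}\int_0^1\Big[(w^{-2}-1)w^4+2(2w^2-1)\Big(w^2-\frac23\Big)\Big]\dd w\\
&=\frac{i|p|^2p}{16}\Big(\frac6{45}+\frac{26}{45}\Big)=\frac{2i}{45}|p|^2p.
\end{align*}
Multiplication by $3/(2\sqrt\pi)$ gives the stated coefficient.
\end{proof}

\begin{proposition}\label{motion}
There is a function $\tilde p$ on $[0,T]$, with $\tilde p(0)=0$ and $|\tilde p-p|\les\delta\tau^{-1/20}$, such that
\begin{equation}\label{force}
\frac{d\tilde p}{dt}=\frac2{\sqrt\pi}\Re\big((1+i)D\big)-c_1\Lambda\big(U(t,0)f_0+g_1\big),\qquad c_1:=\frac{3\sqrt2}{2\pi^{3/2}}.
\end{equation}
For $t\ge1$, in the variable $\theta=\log t$,
\begin{equation}\label{ode}
\frac{d\tilde p}{d\theta}=-\frac2{15\pi}|\tilde p|^2\tilde p+O(|\tilde p|^4)+O(\delta e^{-2\eta\theta}).
\end{equation}
\end{proposition}

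\begin{proof}
Apply $\Lambda$ to \eqref{field}. The terms containing $K_1$, $b$ and $g_0$ are radial and disappear. Recall that $\Lambda=\Lambda\widehat K_0(0)$ and $\widehat K_2(0)=0$. For $K\in\mc W$,
$$
\widehat K(0)X-K*X=\frac d{dt}(K^\sharp*X),\qquad K^\sharp(\sigma):=\int_\sigma^\infty K=O(\jp\sigma^{-1/10}).
$$
Since $\|X\|\les\delta/\tau$, we have $\|K^\sharp*X\|\les\delta\tau^{-1/20}$. Hence $\Lambda(\ve-K_0*\ve-K_2*(d+\dot v))$ is the time derivative of a function that vanishes at $t=0$ and is $O(\delta\tau^{-1/20})$.

By \eqref{Lambda}, the term linear in $y$ contributes
$$\frac{4\pi}{3\sqrt2}\big(d-\Re((1+i)D)\big).$$
As $\dot p=\frac2{\sqrt\pi}d$, we obtain \eqref{force}, with $\tilde p-p$ a constant multiple of the function just mentioned.

By \eqref{errors} and \eqref{inn}, $\|g_1\|_Y\les n^2/\tau+\delta_1^{11/10}\tau^{-41/40}$. By \eqref{basic}, $\|U(t,0)f_0\|_Y\les\delta\tau^{-9/8}$. Finally, \eqref{inn} gives $n\les|p|^2+\delta\tau^{-2\eta}$. Inserting these bounds and \eqref{Dweak} in \eqref{force} gives \eqref{ode}.
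\end{proof}

\subsection{Proof of the main result}\label{final}

\begin{lemma}\label{close}
If $C_0$ is large and $\delta$ is small, then \eqref{boot} and \eqref{unstable} imply \eqref{boot} with $\delta_1/2$ in place of $\delta_1$.
\end{lemma}

\begin{proof}
For $t\le1$ we have $|p|\les\delta$ by Proposition \ref{inner}. For $t\ge1$, the cubic term in \eqref{ode} dominates the quartic one and has the right sign. So $\frac d{d\theta}|\tilde p|\le C\delta e^{-2\eta\theta}$, and $|p|\les\delta$ throughout. By \eqref{inn}, $m\les\delta$. Consequently
\begin{equation}\label{summary}
|v|\les\delta\tau^{-1/2},\qquad|\dot A|+|\dot v|+\|G\|_Z\les\delta\tau^{-1}.
\end{equation}

The function $w=u-Q_A(\cdot-\xi)$ solves
\begin{equation}\label{w}
i\partial_tw+\Delta w=-i\partial_AQ_A\dot A+iv\cdot\nabla Q_A-(e^{iv\cdot y/2}-1)F_A-e^{iv\cdot y/2}G,
\end{equation}
with the right side evaluated at $y=x-\xi$. The last two terms are $O(\delta\tau^{-1/2})$ in $W^{1,11/9}$. The free flow maps this space to $W^{1,11/2}$ with norm $O(\sigma^{-21/22})$.

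For the first two terms, decompose $\partial_AQ_A$ and $\nabla Q_A$ into pieces supported where $\jp y\sim R$, with $R\ge1$ dyadic. These are bump functions of height $R^{-j}$, with $j=1$ and $j=2$ respectively. By scaling, their free evolutions have $W^{1,11/2}$ norm $O(R^{-j+6/11}\jp{\sigma/R^2}^{-21/22})$. Summing in $R$,
$$
\|e^{i\sigma\Delta}\partial_AQ_A\|_{W^{1,11/2}}\les\jp\sigma^{-5/22},\qquad\|e^{i\sigma\Delta}\nabla Q_A\|_{W^{1,11/2}}\les\jp\sigma^{-8/11}.
$$
Duhamel's formula and \eqref{summary} now give
$$\|w\|_{W^{1,11/2}}\les\delta\tau^{-5/22}\log(2\tau)\les\delta\tau^{-11/50}.$$
The implicit constants do not depend on $C_0$, which proves the lemma.
\end{proof}

From now on $C_0$ is fixed.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Global existence.} Take $f_0=f+h\mc Y$ with $|h+\alpha(f)|\le\delta$. Then \eqref{boot} and \eqref{unstable} hold at $t=0$. By Lemma \ref{close} and the embedding $W^{1,11/2}\subset L^\infty$, the solution exists and satisfies \eqref{boot} as long as \eqref{unstable} holds.

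The equation for $\ve$ is
$$
\partial_t\ve=i(\Delta+V_A)\ve+iN-\partial_AQ_A\dot A+i\big(\tfrac14|v|^2-\tfrac12\dot v\cdot y\big)(Q_A+\ve).
$$
The functional $\alpha_A$ annihilates $\partial_AQ_A$, $iQ_A$ and $iy_jQ_A$. Since $\ve$ is bounded, $|N|\les|\ve|^2$. Hence
$$
\frac d{dt}\alpha_A(\ve)=\lambda|A|^{-4}\alpha_A(\ve)+O(\delta^2\tau^{-2}).
$$
So whenever equality holds in \eqref{unstable}, the boundary is crossed transversally outward.

Suppose that equality were eventually reached for every $h$ in the above interval. The sign of $\alpha_A(\ve)$ at the first such time would then be a continuous function of $h$, taking opposite values at the two endpoints. This is impossible. Thus, for some $h$, the solution is global and all the preceding estimates hold on $[0,\infty)$. In particular, \eqref{decay} holds. We now study this solution.

\emph{The alternative in \textup{(3)}.} Let $\rho=|\tilde p|\les\delta$, and let $C_1$ be a large constant. Suppose first that $\rho\le C_1\delta e^{-2\eta\theta}$ for all $\theta\ge0$. Then $|p|+n\les\delta t^{-2\eta}$, and \eqref{slow} follows from \eqref{xiA} and \eqref{inn}.

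Otherwise, at some $\theta_0\ge0$,
\begin{equation}\label{criterion}
\rho>C_1\delta e^{-2\eta\theta}.
\end{equation}
While \eqref{criterion} holds, \eqref{ode} gives $\rho'\ge-\frac\eta2\rho$. So \eqref{criterion} persists, and $\rho\ge ce^{-\eta\theta/2}$ for some $c>0$. The last error in \eqref{ode} is therefore $O(\rho^4)$, with a constant that depends on the solution.

Equation \eqref{ode} also shows that $\rho^3$ is integrable and $\rho'$ is bounded, so $\rho\to0$. We conclude that
$$
(\rho^{-2})'=\frac4{15\pi}+O(\rho),\qquad(\tilde p/\rho)'=O(\rho^3).
$$
It follows that $\rho^{-2}=\frac4{15\pi}\theta+O(\sqrt\theta)$, and that $\tilde p/\rho=\omega+O(\theta^{-1/2})$ for some unit vector $\omega$. Hence
$$p=\sqrt{\frac{15\pi}{4\theta}}\ \omega+O(\theta^{-1}),\qquad m\les\theta^{-1/2},\qquad n\les\theta^{-1}.$$
Now \eqref{xiA} gives \eqref{drift}. In both cases $A(t)\to1$.

\emph{Part \textup{(4)}.} We integrate \eqref{force} up to $t_0=\delta^{-5}$. The terms $D$ and $g_1$ contribute $O(\delta^2\log t_0+\delta^{11/10})$. Next,
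$$U(t,0)f_0=e^{-iv\cdot y/2}(e^{it\Delta}f_0)(y+\xi).$$
Move the translation and the phase onto $\nabla F_1$, and use $|\xi|+|v|\les\delta\sqrt\tau$. This gives
$$
|\Lambda(U(t,0)f_0-e^{it\Delta}f_0)|\les\delta\tau^{-9/8}\min(1,\delta\sqrt\tau)\les\delta^{11/10}\tau^{-43/40}.
$$
Finally,
$$
\int_0^\infty\Lambda e^{it\Delta}f_0\dd t=\int\nabla W\,\Im f_0\dd x=-\tfrac12P+O(\delta^2),
$$
and the part of this time integral beyond $t_0$ is $O(\delta t_0^{-1/8})$. Therefore
$$\tilde p(t_0)=\tfrac12c_1P+O(\delta^{11/10}).$$
Since $\delta t_0^{-2\eta}=\delta^{11/10}$, condition \eqref{criterion} holds at $t_0$ if $|P|\ge C\delta^{11/10}$.

\emph{Scattering.} Let $\chi\in C_c^\infty$ equal $1$ near the origin, and put
$$R=\tau^{1/10},\qquad\Psi(t,y)=\tfrac i2\chi(y/R)\,(v\cdot y)\,Q_A(y).$$
Then $\|\Psi\|_{\dot H^1}\les|v|\sqrt R\les\delta\tau^{-9/20}$. By \eqref{w} and the identity $\Delta(yQ_A)=2\nabla Q_A-yF_A$, applying $i\partial_t+\Delta$ to $w-\Psi(t,\cdot-\xi)$ gives
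\begin{align*}
&-i\partial_AQ_A\dot A-\big(e^{iv\cdot y/2}-1-\tfrac i2v\cdot y\big)F_A-e^{iv\cdot y/2}G\\
&\qquad-i(\partial_t-v\cdot\nabla)\Psi+\tfrac i2\Delta\big((1-\chi(y/R))(v\cdot y)Q_A\big).
\end{align*}
By \eqref{summary}, the gradient of the first term is $O(\delta)$ in $L^{20/17}_tL^{5/3}_x$. The gradients of the others have $L^{6/5}_x$ norm at most
$$C\delta\big(\tau^{-1}+\tau^{-1}R^{3/2}+\tau^{-1/2}R^{-1/2}\big)\in L^2_t.$$
Both spaces are dual Strichartz spaces. By \cite{keta}, $\sup_t\|w\|_{\dot H^1}\les\delta$, and $e^{-it\Delta}w(t)$ converges in $\dot H^1$. Since $A\to1$, this proves \eqref{scatter}.

\emph{Part \textup{(1)}.} All norms here are in $\dot H^1$. The solution $u$ just constructed stays within $O(\delta)$ of $W(\cdot-\xi(t))$. Let $u'$ be another solution, fix a large time $T_0$, and put
$$\phi_k=(u'-u)(kT_0,\cdot+\xi(kT_0)).$$
By the local theory in $\dot H^1$ (see \cite{keme}), the time $T_0$ map is $C^1$ near $W$, with differential $e^{T_0\mc L}$ at $W$. Consecutive centers differ by $O(\delta T_0)$. Choose $\delta_2$ small depending on $T_0$, and $\delta_0\ll\delta_2$. If $\|\phi_k\|\le\delta_2$, then \eqref{growth} gives
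$$
\|\phi_{k+1}-e^{\lambda T_0}\alpha(\phi_k)\mc Y\|\le CT_0\|\phi_k\|,
$$
with $C$ independent of $T_0$. For large $T_0$, the cone $\|\phi\|\le2\|\mc Y\|\,|\alpha(\phi)|$ is therefore preserved, and in it $|\alpha(\phi_k)|$ at least doubles at each step.

So if $\phi_0\ne0$ lies in the cone and $\|\phi_0\|\le\delta_2$, then for some $k$ we have
$$\delta_2<\|\phi_k\|\le C(T_0)\delta_2,\qquad|\alpha(\phi_k)|\gtrsim\|\phi_k\|.$$
Since $\alpha$ vanishes on the tangent space $\mc M$ of $\mc Q$ at $W$, the distance from $u'(kT_0)$ to $\mc Q$ is then at least $c\delta_2$. Take $\delta_*$ to be a sufficiently small multiple of $\delta_2$, and $\delta_0\ll\delta_*$.

The difference $f'-f+(h'-h)\mc Y$ of two initial data is a nonzero element of the cone whenever $|h'-h|>C\|f'-f\|$. Taking $f'=f$ proves the uniqueness of $h$, and the general case gives the Lipschitz bound. Clearly $h(0)=0$.
\end{proof}

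\end{document}
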